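\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bP}{\mathbb P}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\OO}{\mathcal O}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\lct}{\operatorname{lct}}
\newcommand{\up}[1]{\lceil #1\rceil}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{op}[thm]{Open problem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\numberwithin{equation}{section}

\title{On the bound 27 for pluricanonical maps of 3-folds of general type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $V$ be a nonsingular projective 3-fold of general type. Hacon and McKernan asked whether the pluricanonical map $\Phi_m$ is birational for all $m\geq 27$. We prove that it is if $\chi(\OO_V)\leq 1$, where the bound is optimal, and also if $\Vol(V)\geq\frac1{292}$. More generally, $\Phi_m$ is birational whenever $m\geq27$ and $(m-1)^3\Vol(V)\geq 60$. The question is thereby reduced to 3-folds with a nonzero holomorphic 2-form and with $\frac1{420}<\Vol(V)<\frac1{292}$.
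\end{abstract}
\maketitle

\section{\bf Introduction}

By Hacon--McKernan \cite{HM}, Takayama \cite{Ta} and Tsuji, the map $\Phi_m$ of a variety of general type is birational once $m$ exceeds a constant depending only on the dimension. The optimal ranges are $m\geq3$ for curves and $m\geq5$ for surfaces. In dimension three the expected range comes from one example.

\begin{exmp}[Iano-Fletcher \cite{IF}]\label{X46}
A general $X_{46}\subset\bP(4,5,6,7,23)$ has $\chi(\OO)=1$ and volume $\frac1{420}$, and its map $\Phi_{26}$ is not birational.
\end{exmp}

\begin{op}[{\cite[Question 1.6]{HM}}]\label{op}
Is $\Phi_m$ birational for all $m\geq27$ and all nonsingular projective 3-folds $V$ of general type?
\end{op}

J.~A.~Chen and M.~Chen \cite[Theorem 1.6]{CC3} proved that $\Vol(V)\geq\frac1{1680}$ and that $\Phi_m$ is birational for $m\geq61$. M.~Chen \cite{Ch} lowered $61$ to $57$, and Zhang \cite{Zh} obtained generic finiteness for $m\geq38$. Recently Bie, Du and Yu proved the optimal inequality $\Vol(V)\geq\frac1{420}$ and classified the cases of equality \cite{BDY1,BDY2}.

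Our main result replaces $61$ by the expected number, outside a short interval of volumes.

\begin{thm}\label{main}
Let $V$ be a nonsingular projective 3-fold of general type. Then $\Phi_m$ is birational for all $m\geq27$ in each of the following cases:
\begin{itemize}
\item[(1)] $\chi(\OO_V)\leq1$ (for instance, $V$ has no nonzero holomorphic 2-form);
\item[(2)] $\Vol(V)\geq\frac1{292}$.
\end{itemize}
\end{thm}

Statement (1) is optimal by Example \ref{X46}. Statement (2) is a special case of the next theorem.

\begin{thm}\label{vol}
Let $V$ be a nonsingular projective 3-fold of general type. If $m\geq27$ and $(m-1)^3\Vol(V)\geq60$, then $\Phi_m$ is birational.
\end{thm}

\begin{cor}\label{rest}
Suppose that $\Phi_m$ is not birational for some $m\geq27$. Then $p_g(V)=q(V)=0$, $h^{2,0}(V)>0$ and
$$\frac1{420}<\Vol(V)<\frac{60}{(m-1)^3}.$$
In particular $m\leq30$.
\end{cor}

We do not settle Problem \ref{op} for the 3-folds in Corollary \ref{rest}. Our proof starts from a divisor which is not log canonical at two given points. The dimension count producing it needs $(m-1)^3\Vol(V)>54$, so the constant $60$ is close to the limit of the method.

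We cut down log canonical centres as in Kawamata \cite{Ka97} and Helmke \cite{He}, and we keep track of Helmke's deficiency. Todorov \cite{To} and Di Biagio \cite{DB} used log canonical centres for 3-folds of large volume. Three points allow us to reach small volumes.
\begin{itemize}
\item[$\circ$] Multiplicity is replaced by a monomial valuation with three different weights, in very general coordinates. Curves of genus $2$ or $3$ are too few to be tangent to the unfavourable directions.
\item[$\circ$] Along a surface, the square root of the restricted volume is concave, and adjunction bounds its slope. This refines the canonical restriction inequality \cite[Lemma 2.1]{CC3}.
\item[$\circ$] Along a curve, the non-Gorenstein points of the canonical model improve subadjunction. This is a counterpart of the iterated estimates for $\xi$ in \cite[Section 3]{CC3}.
\end{itemize}

Section 2 fixes the valuations. Section 3 treats surface centres. Section 4 treats curve centres and proves Theorem \ref{vol}. In Section 5 we study 3-folds of small volume with $\chi(\OO)=1$ by means of baskets; only there do we use the preprints \cite{BDY1,BDY2}.

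We work over $\mathbb C$. The symbol $\sim_\bQ$ denotes $\bQ$-linear equivalence, and ``lc'' means log canonical.

\section{\bf Preliminaries}

If $q(V)>0$, then $\Phi_m$ is birational for $m\geq7$ by Chen--Hacon \cite{CH}. So we assume $q(V)=0$ throughout. Let $X$ be the canonical model of $V$. Then $K:=K_X$ is ample, $K^3=\Vol(V)$, and the group of Weil divisor classes of $X$ is countable. In Sections 2--4 we fix $m$ and assume
\begin{equation}\label{hyp}
n:=m-1\geq26,\qquad L:=nK,\qquad L^3\geq60 .
\end{equation}

\subsection{Very general points}

Let $X'\to X$ be a resolution which is an isomorphism over the smooth locus. A curve $C\subset X'$ not contained in the exceptional locus has $K_{X'}\cdot C\geq1$.

We recall some standard deformation theory. Let $C$ be a general member of a $d$-dimensional family of distinct irreducible curves of geometric genus $g$ on a smooth projective 3-fold $Y$. Let $N$ be the normal sheaf of the normalization map, modulo torsion. Then $h^0(N)\geq d$ and $\deg N\leq 2g-2-K_Y\cdot C$. If the family covers $Y$, then $N$ is generically generated, so that
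\begin{equation}\label{cover}
K_Y\cdot C\leq 2g-2.
\end{equation}
``Genus'' will always mean geometric genus.

\begin{lem}\label{curves}
Let $x\neq y$ be smooth points of $X$.
\begin{itemize}
\item[(i)] If $x$ is very general, every curve through $x$ has genus $\geq2$, and at most countably many have genus $2$.
\item[(ii)] Consider the curves of genus $3$ which pass through $x$ and $y$ and are smooth at both. Their tangent directions at $x$ lie in a countable union of proper closed subsets of the plane of directions.
\end{itemize}
\end{lem}
\begin{proof}
The curves in question fall into countably many irreducible families.

(i) The first assertion follows from (\ref{cover}). For a covering family of genus $2$ we have $\deg N\leq1$. Suppose $h^0(N)\geq3$. Then some nonzero section has a zero, and it spans a line subbundle of degree $\geq1$. The quotient is generically generated. So the two degrees are $1$ and $0$, and $h^0(N)\leq2$, a contradiction. Hence the family has dimension $2$, and only finitely many of its members pass through a general point.

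(ii) Suppose that the directions of one family are dense. Let $Y$ be the blow-up of $X'$ at $x$ and $y$. The closure of the locus swept out by the strict transforms is irreducible and properly contains an exceptional plane. So the family covers $Y$. But $K_Y\cdot C\geq1+2+2$, contradicting (\ref{cover}).
\end{proof}

From now on $x\neq y$ are two smooth points, each very general in the following sense. Lemma \ref{curves}(i) holds at the point. Moreover, for every nonempty complete linear system $|S|$ of Weil divisors, the point is not a base point, its image is a smooth point of the closure of the image of $\Phi_{|S|}$, and $\Phi_{|S|}$ is smooth there as a map to this closure. These conditions exclude countably many proper closed subsets. To prove Theorem \ref{vol} it suffices to separate $x$ and $y$ by $|mK|$.

\subsection{The valuations}

At each $P\in\{x,y\}$ choose algebraic local coordinates $z_1,z_2,z_3$ with very general linear parts. Then the following hold at $P$.
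\begin{itemize}
\item[(G1)] No curve of genus $2$ which is smooth at $P$ is tangent to $\{z_3=0\}$.
\item[(G2)] No curve as in Lemma \ref{curves}(ii) is tangent to the $z_1$-axis.
\item[(G3)] If $S\ni P$ is a prime divisor with $h^0(S)=2$, then $S$ is smooth at $P$ and transversal to the $z_1$-axis.
\item[(G4)] If a member of a complete linear system has tangent cone $z_3^2=0$, then every quadratic form is the term of degree two of some section vanishing to order $\geq2$ at $P$.
\end{itemize}
For (G4), note that these terms form a linear subspace, and that a proper subspace does not contain a general square.

Let $w=w_P$ be the monomial valuation with weights
$$(a_1,a_2,a_3)=\Big(\frac{16}{65},\frac{21}{65},\frac{28}{65}\Big).$$
The weights add up to $1$, so $w(B)\leq1$ whenever $(X,B)$ is lc at $P$. Set
$$\Pi:=a_1a_2a_3,\qquad N_0:=2/\Pi=58.38\ldots$$
The ideal $\{w\geq t\}$ has colength $t^3/(6\Pi)+O(t^2)$. Since $L^3>N_0$, there is an effective $\bQ$-divisor $D$ with
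\begin{equation}\label{D}
D\sim_\bQ L,\qquad w_x(D)>1,\qquad w_y(D)>1.
\end{equation}

\subsection{Divisors of types I and II}

\begin{defn}
Let $B\sim_\bQ\lambda L$ be effective.
\begin{itemize}
\item[(I)] $B$ has \emph{type I} if, after possibly exchanging $x$ and $y$, the pair $(X,B)$ is lc but not klt at $x$, and is not lc at $y$. We call $x$ the \emph{marked point}.
\item[(II)] $B$ has \emph{type II} if $(X,B)$ is lc but not klt at both points, with the same minimal lc centre. Both points are then \emph{marked}.
\end{itemize}
The minimal lc centre at a marked point is called the \emph{centre} of $B$.
\end{defn}

The centre is normal at the marked points \cite{Ka97}. We use two standard perturbations.

(P1) Suppose that $(X,B)$ is non-klt at both points and lc at one of them at least, but that $B$ has neither type. Then the pair is lc at both points, with different minimal centres $W_x$ and $W_y$. By minimality we may assume $x\notin W_y$. Add a small multiple of a pluricanonical divisor which contains $W_y$ and avoids $x$. The result has type I and is unchanged near $x$.

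(P2) Let $B$ have type I or II, with centre $W$, and let $\varepsilon>0$. There is a divisor $B'\geq(1-\varepsilon)B$ of the same type and centre, with $B'\sim_\bQ\lambda'L$ and $\lambda'\leq\lambda+\varepsilon$, which has only one lc place whose centre contains a marked point. This is tie breaking \cite[Proposition 8.7.1]{Ko}, applied away from the non-klt centres not containing $W$.

\section{\bf Cutting down surfaces}

\subsection{Restricted volumes}

Let $S$ be a prime divisor through $x$ or $y$. Then $h^0(S)\geq2$ and $|S|$ has no fixed part. Its general member is prime: this follows from Bertini's theorem unless $|S|$ is composed with a pencil, and such a pencil is rational and equals $|S|$ because $S$ is prime.

Take a resolution $\pi:X'\to X$ on which the strict transform of $S$ is smooth and the strict transform $M$ of a general member of $|S|$ is free. Put
$$k:=\sqrt{\Vol(K_M)},\qquad\tau:=\sup\{s\mid L-sS\text{ is big}\}.$$
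For rational $s\in[0,\tau)$ define $F(s)\geq0$ by
$$F(s)^2=\lim_j\frac{2}{j^2}\dim\frac{H^0(X,jL-jsS)}{H^0(X,jL-(js+1)S)},$$
where $j$ runs over sufficiently divisible integers.

\begin{lem}\label{concave}
$F$ extends to a concave function on $[-26,\tau)$, and
$$F(-26)\geq26k,\qquad L^3=3\int_0^\tau F(s)^2\,ds .$$
\end{lem}
\begin{proof}
We use \cite[Theorem 4.26, Corollary 4.27]{LM}: if a prime divisor $E$ is not contained in the augmented base locus of a big class $A$, then the restricted volumes of $A-sE$ on $E$ are the normalized volumes of parallel slices of an Okounkov body of $A$.

This gives $3F(s)^2=-\frac{d}{ds}\Vol(L-sS)$ and the integral formula. In particular $F$ depends only on the class of $S$, so $F(s)^2$ is also the restricted volume of $nK_{X'}-sM$ on $M$. The latter is defined for $s\geq-n$, and its square root is concave by the Brunn--Minkowski inequality.

By Kawamata's extension theorem \cite[Theorem A]{Ka99}, the map $H^0(j(K_{X'}+M))\to H^0(jK_M)$ is surjective for $j\geq2$. Thus $F(-n)=nk$. Concavity and $F(0)\geq0$ give $F(-26)\geq26k$.
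\end{proof}

\begin{lem}\label{k}
We have $k^2\geq1$. Moreover:
\begin{itemize}
\item[(i)] if $h^0(S)\geq3$, then $k^2\geq2$;
\item[(ii)] if $P\in\{x,y\}$ is an isolated singular point of $S$, then $k^2\geq4$;
\item[(iii)] if in (ii) the tangent cone is $z_3^2=0$, then $k^2\geq7$.
\end{itemize}
\end{lem}
\begin{proof}
By adjunction, $K_M-(\pi^*K+M)|_M$ is $\bQ$-effective. So $M$ is of general type, $k^2$ is a positive integer, and $k^2\geq M^3$.

(i) Let $Q$ be the pull-back to $M$ of the canonical class of its minimal model. Since $M|_M$ is a nonzero free divisor, $k^2\geq Q\cdot\pi^*K|_M+Q\cdot M|_M>1$.

(ii) Near $P$, the divisor $S$ is the inverse image of a hyperplane section under the smooth map $\Phi_{|S|}$. The singularity is isolated, so the image $Z$ is a 3-fold. The hyperplane section is singular, so $\deg Z\geq2$. If $\Phi_{|S|}$ is not birational, then $M^3\geq4$. If it is birational, then $\deg Z\geq4$, since 3-folds of degree $\leq3$ are uniruled.

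(iii) The sections give all 1-jets at $P$, and all quadratic terms by (G4). So $h^0(S)\geq10$ and $\deg Z\geq7$.
\end{proof}

\subsection{The key inequality}

\begin{prop}\label{key}
Let $B_0\sim_\bQ\lambda_0L$, with $\lambda_0<1$, have type I or II, and let its centre be a surface $S$. Put $\sigma_P:=w_P(S)$. Then there is a rational $s\in[0,1]$, with $s=0$ in type I, such that
\begin{equation}\label{keyineq}
F(s)^2>\frac1\Pi\sum_{P\ \mathrm{marked}}\sigma_P(1-s\sigma_P)^2 .
\end{equation}
\end{prop}
\begin{proof}
The pair $(X,B_0)$ is plt at each marked point $P$. So $S$ has at worst a Du Val singularity at $P$, and $\sigma_P\leq2a_3<1$. Also $\tau>1$, since $B_0\geq S$ and $\lambda_0<1$.

\medskip\noindent{\bf Type I.}
Suppose $F(0)\leq a<26k$. Lemma \ref{concave} gives $F(s)\leq a-(k-\frac a{26})s$ for $s\geq0$, hence
$$L^3\leq\frac{a^3}{k-a/26}.$$
If (\ref{keyineq}) fails for $s=0$, Lemma \ref{k} allows the following values.
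\begin{center}
\begin{tabular}{|l|c|c|c|c|}
\hline
$S$ at $x$ & $\sigma_x\leq$ & $a$ & $k^2\geq$ & $L^3<$\\ \hline
smooth & $28/65$ & $3.55$ & $1$ & $52$\\
double point, tangent cone not $z_3^2$ & $49/65$ & $4.70$ & $4$ & $58$\\
tangent cone $z_3^2$ & $56/65$ & $5.02$ & $7$ & $52$\\ \hline
\end{tabular}
\end{center}
Each line contradicts (\ref{hyp}).

\medskip\noindent{\bf Type II.}
Suppose that (\ref{keyineq}) fails on $[0,1]$. Write $\sigma_x=\sigma+\delta$ and $\sigma_y=\sigma-\delta$. Then
$$\sum_P\sigma_P(1-s\sigma_P)^2=2\sigma(1-s\sigma)^2+2s\delta^2(3s\sigma-2).$$
With $s_0:=\min\{1,\frac2{3\sigma}\}$ we obtain
$$F(s)\leq\ell(s):=\sqrt{N_0\sigma}\,(1-s\sigma)\qquad(0\leq s\leq s_0).$$
Put $r:=\ell(s_0)$. Then $r^2=N_0\sigma(1-\sigma)^2$ if $s_0=1$, and $r^2=N_0\sigma/9$ otherwise. In both cases $r^2\leq4N_0/27$, so $r<2.95$.

Let $-\mu$ be the slope of a supporting line of $F$ at $s_0$, so that
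$$F(s)\leq r+\mu(s_0-s)\qquad(-26\leq s<\tau).$$
Taking $s=-26$ gives $\mu\geq\mu_1:=(26k_0-r)/27>0$ for any $k_0\in[1,k]$. Let $-\mu_2$ be the slope of $\ell$.

If $\mu\geq\mu_2$, then $F\leq\ell$ on all of $[0,\tau)$. So $L^3\leq3\int_0^{1/\sigma}\ell^2=N_0<60$.

If $\mu<\mu_2$, integration gives $L^3\leq(r+\mu s_0)^3/\mu$. The right side is convex in $\mu$, and it equals $N_0$ at $\mu_2$. Therefore
$$L^3\leq\max\Big\{N_0,\ \frac{(r+\mu_1)^3}{\mu_1}\Big\},\qquad
\frac{(r+\mu_1)^3}{\mu_1}=\frac{26^3(k_0+r)^3}{27^2(26k_0-r)}.$$
The last expression increases with $r$. If $h^0(S)\geq3$, take $k_0=\sqrt2$; at $r=2.95$ the expression is less than $59.3$. If $h^0(S)=2$, then $\sigma=a_1$ by (G3), so $r^2=49/6$ and $r<2.86$. With $k_0=1$ the expression is then less than $59.93$. In every case (\ref{hyp}) is contradicted.
\end{proof}

\begin{cor}\label{cut}
There is a divisor $B\sim_\bQ\lambda L$ of type I or II, with $\lambda<1$, whose centre $W$ has dimension $\leq1$ and which satisfies
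\begin{equation}\label{def}
\lambda+a_i\,\lct_P(X,B;\{z_i=0\})<1
\end{equation}
for every marked point $P$ and every $i$ with $z_i|_W\neq0$.
\end{cor}
\begin{proof}
Multiply the divisor (\ref{D}) by the larger of its lc thresholds at $x$ and $y$, and apply (P1) if needed. We get $B_0\sim_\bQ\lambda_0L$ of type I or II with $w_P(B_0)>\lambda_0$ at the marked points. Thus $\lambda_0<1$. If $B_0+e\{z_i=0\}$ is lc at $P$, then $w_P(B_0)+ea_i\leq1$. So $B=B_0$ works unless the centre is a surface $S$.

In that case take $s$ as in Proposition \ref{key}. Let $f$ be a local equation of $S$ at $P$. The ideal $(f)+\{w\geq t\}$ has colength $\sigma_Pt^2/(2\Pi)+O(t)$, because the initial form of $f$ has weighted degree $\sigma_P$. By (\ref{keyineq}) there is therefore an effective divisor
$$B_1=sS+B_1^\circ\sim_\bQ L,\qquad S\not\subset\operatorname{Supp}B_1^\circ,$$
with the following property. Near each marked point $P$ we have $B_1^\circ|_S=G_P|_S$ for a local effective $\bQ$-divisor $G_P$ with $w_P(sS+G_P)>1$.

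For $0\leq t\leq1$ put
$$B(t):=(1-st)B_0+tB_1\sim_\bQ\lambda(t)L,\qquad \lambda(t)=(1-st)\lambda_0+t,$$
and near $P$ put $\widetilde B(t):=(1-st)B_0+t(sS+G_P)$. Both divisors contain $S$ with coefficient one, and they induce the same divisor on $S$. By inversion of adjunction \cite{Kk07}, one is lc at $P$ if and only if the other is. This remains true after adding to both an effective divisor not containing $S$. Furthermore
\begin{equation}\label{heavy}
w_P(\widetilde B(t))>\lambda(t),\qquad w_P(\widetilde B(1))>1.
\end{equation}
So $B(1)$ is not lc at any marked point.

Let $t$ be the largest number such that $B(t)$ is lc at some point marked for $B_0$. At such a point there is an lc place other than $S$, so the minimal centre is properly contained in $S$. The pair is non-klt at both $x$ and $y$. If $B_0$ has type I, it is still not lc at $y$, because $s=0$ and so $B(t)\geq B_0$.

If $z_i|_W\neq0$, then $\{z_i=0\}$ does not contain $S$. Hence (\ref{heavy}) gives $\lambda(t)<1$ and (\ref{def}), as it did for $B_0$. These strict inequalities survive (P1).
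\end{proof}

\section{\bf Birationality}

Take $B$ as in Corollary \ref{cut} and apply (P2) with $\varepsilon$ small. Inequality (\ref{def}) is preserved, as one sees on a divisor computing the threshold. Let $c\in\{1,2\}$ be the number of marked points.

Choose the Weil divisor $K$ with support avoiding $x$ and $y$. Let $\pi:X'\to X$ be a log resolution of $B$, $K$ and the closures of the divisors $\{z_i=0\}$. Write
$$K_{X'}+E+\Gamma=\pi^*(K+B),$$
where $E$ is the lc place given by (P2). It is exceptional, since $\dim W\leq1$. Every component of $\Gamma$ whose image contains a marked point has coefficient $<1$.

For $j\in\bZ$ put $N_j:=\up{j\pi^*K-\Gamma}$. Then
$$\pi_*\OO(N_j)\subset\OO_X(jK),\qquad N_j-E=K_{X'}+\up{\pi^*((j-1)K-B)}.$$
By the Kawamata--Viehweg vanishing theorem, the maps
\begin{gather}
\pi_*\OO_{X'}(N_j)\longrightarrow\pi_*\OO_E(N_j)\quad(j\in\bZ),\label{loc}\\
H^0(X',N_m)\longrightarrow H^0(E,N_m|_E)\label{glob}
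\end{gather}
are surjective; the second uses $\lambda<1$.

In type I, every section of $N_m$ vanishes at $y$ as a section of $mK$. If $W$ is a point, then $B$ has type I and $N_m|_E$ is effective. So (\ref{glob}) gives a section which does not vanish at $x$, and $x$ and $y$ are separated.

\subsection{Subadjunction on a curve}

Assume now that $W$ is a curve, with normalization $\nu:C\to W$ of genus $g\geq2$. It is smooth at the marked points. Let $\Theta$ be the $\bQ$-divisor $\nu^*K$, and set
$$\xi:=\deg\Theta,\qquad d:=L\cdot W=n\xi.$$
By (\ref{loc}) with $j=0$, the induced map $f:E\to C$ has connected fibres, and $f_*\OO_E(\up{-\Gamma})$ has rank one.

For $Q\in C$ let $t_Q$ be the largest $t\in\mathbb R$ such that $(E,\Gamma|_E+tf^*Q)$ is sub-lc over $Q$. Put $\Delta:=\sum(1-t_Q)Q$. By Kawamata's theorem \cite[Theorem 2]{Ka98}, the moduli part $\nu^*(K+B)-K_C-\Delta$ is nef, that is,
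\begin{equation}\label{sub}
\xi+\lambda d\geq2g-2+\deg\Delta.
\end{equation}
The coefficient of $\up{j\Theta-\Delta}$ at $Q$ is less than $j\Theta_Q+t_Q$. Hence
\begin{equation}\label{pull}
f^*\up{j\Theta-\Delta}\leq N_j|_E .
\end{equation}

\begin{lem}\label{Delta}
\begin{itemize}
\item[(i)] The sum of the coefficients of $\Delta$ at the unmarked points of $C$ is at least $1-\xi$.
\item[(ii)] If $P$ is marked and $z_i$ is a local parameter of $C$ at $P$, then $0<t_P<(1-\lambda)/a_i$.
\end{itemize}
\end{lem}
\begin{proof}
(i) By (\ref{loc}) and (\ref{pull}), every local section of $\nu_*\OO_C(\up{j\Theta-\Delta})$ is the restriction of a local section of $\OO_X(jK)$. Hence $\up{j\Theta-\Delta}\leq j\Theta$ for all $j$. Let $r_Q$ be the denominator of $\Theta_Q$. Choosing $j$ so that $j\Theta_Q$ has fractional part $1-1/r_Q$, we get
$$\Delta_Q\geq1-1/r_Q\geq0.$$
Marked points have $r_Q=1$. If no $r_Q$ exceeds $1$, then $\xi\geq1$. If exactly one does, then $\xi\geq1/r_Q$. If two do, the sum is at least $1$. In each case (i) follows.

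(ii) The coefficients of $\Gamma$ are less than $1$ near $\pi^{-1}(P)$, so $t_P>0$. Let $0\leq e<t_P$ be rational and let $H=\{z_i=0\}$. Near $P$, both (\ref{loc}) and (\ref{pull}) hold with $\Gamma+e\pi^*H$ and $\Delta+eP$ in place of $\Gamma$ and $\Delta$. Taking $j=0$, we lift the function $1$ on $C$ to a local section of $\pi_*\OO(\up{-\Gamma-e\pi^*H})$. This section is a unit at $P$, so $(X,B+eH)$ is lc at $P$. Thus $t_P\leq\lct_P(X,B;H)$, and (\ref{def}) applies.
\end{proof}

\subsection{Proof of Theorem \ref{vol}}

It remains to separate $x$ and $y$ when $W$ is a curve. For a marked point $P$, let $\rho_P$ be the largest $a_i$ such that $z_i$ is a local parameter of $C$ at $P$. By (G1), $\rho_P=a_3$ if $g=2$. By (G2), $\rho_P\geq a_2$ if $g=3$ and $c=2$. Put
$$R:=\sum_{P\ \mathrm{marked}}\frac1{\rho_P},\qquad G:=2g-1+c.$$
The following table shows that $R\leq\frac{13}{14}G$.
\begin{center}
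\begin{tabular}{|c|c|c|c|c|c|}
\hline
$(c,g)$ & $(1,2)$ & $(1,\geq3)$ & $(2,2)$ & $(2,3)$ & $(2,\geq4)$\\ \hline
$R\leq$ & $65/28$ & $65/16$ & $65/14$ & $130/21$ & $65/8$\\ \hline
$13G/14\geq$ & $26/7$ & $39/7$ & $65/14$ & $13/2$ & $117/14$\\ \hline
\end{tabular}
\end{center}

Let $t$ be the sum of the $t_P$ over the marked points. Lemma \ref{Delta}(ii) gives $t<\frac{13}{14}(1-\lambda)G$. Since $\xi\leq d/26$, Inequality (\ref{sub}) and Lemma \ref{Delta}(i) give
$$\Big(\lambda+\frac1{13}\Big)d\geq\lambda d+2\xi\geq G-t>\Big(\lambda+\frac1{13}\Big)\frac{13}{14}G.$$
So $d>\frac{13}{14}G$, and therefore $(1-\lambda)d>t$.

Consider $A:=\up{m\Theta-\Delta}$. At a marked point its coefficient is $0$, so rounding up adds $1-t_P$ there. Using (\ref{sub}) again,
$$\deg A\geq m\xi-\deg\Delta+c-t\geq 2g-2+c+(1-\lambda)d-t>2g-2+c.$$
By (\ref{glob}) and (\ref{pull}), every section of $A$ lifts to a section of $N_m$. In type II, $A$ is very ample, so the lifts separate $x$ and $y$. In type I, $A$ is free, so some lift is nonzero at $x$, while all lifts vanish at $y$. This proves Theorem \ref{vol}. \qed

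\medskip
As $26^3>60\cdot292$, Theorem \ref{main}(2) follows.

\section{\bf Threefolds with $\chi(\OO_V)=1$}

If $p_g(V)>0$, then $\Phi_m$ is birational for $m\geq18$ by \cite[Theorem 8.1]{CC3}. If $p_g=q=0$, then $\chi(\OO_V)=1+h^{2,0}(V)$. So for Theorem \ref{main}(1) we may assume
$$(\sharp)\qquad p_g=q=0,\qquad\chi(\OO_V)=1,\qquad K^3<\tfrac1{292}.$$

\subsection{The baskets}

Let $B_V$ be Reid's basket of a minimal model of $V$. Recall from \cite{Re} that for $j\geq1$
\begin{equation}\label{RR}
\chi((j+1)K)-\chi(jK)=\frac{j^2}2K^3-2\chi(\OO_V)+\sum_{(b,r)\in B_V}\frac{\overline{jb}(r-\overline{jb})}{2r},
\end{equation}
and that $\chi(jK)=P_j$ for $j\geq2$. We use the following known results.
\begin{itemize}
\item[(a)] If $P_j\geq2$ for some $j\leq6$, then $K^3\geq\frac1{224}$. If $P_7\geq2$, then $K^3\geq\frac1{336}$. See \cite[Theorem 4.1]{CC3}.
\item[(b)] If $\chi(\OO_V)=1$, then $P_{j+2}\geq P_j+P_2$ for $j\geq2$. See \cite[Lemma 3.2]{CC2}.
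\end{itemize}

\begin{prop}\label{baskets}
Assume $(\sharp)$. Then either $K^3=\frac1{420}$, or $K^3=\frac1{390}$ and $B_V$ is one of
$$B'=\{(6,13),(1,3),(3,10)\},\qquad B''=\{(1,2),(6,13),(1,3),2\times(1,5)\}.$$
\end{prop}
\begin{proof}
By (a) and (b) we have $P_2=0$, $P_3\leq P_5\leq1$, $P_4\leq P_6\leq1$ and $P_5\leq P_7$. Also $P_3\leq P_6$. Consider the unpacking $B^{(5)}$ of $B_V$, and let $\sigma$ be the number of its pairs $(1,r)$ with $r\geq5$. By \cite[(3.6)--(3.10)]{CC1}, its multiplicities and volume satisfy
\begin{gather*}
n_{1,2}=3-3P_3+P_4-2P_5+P_6+\sigma,\qquad n_{2,5}=2-P_3+2P_5-P_6-\sigma,\\
n_{1,3}=2+3P_3-3P_4-P_5+P_6+\sigma,\qquad n_{1,4}=1+P_3+2P_4-P_5-\sigma,\\
n_{1,5}+2\sum_{r\geq6}n_{1,r}=P_4+P_5+P_6-P_3-P_7,\\
K^3(B^{(5)})=\frac{1-3P_3+P_5+2P_6-13\sigma}{60}+\sum_{r\geq5}\frac{n_{1,r}}r>0 .
\end{gather*}
There are eleven solutions.
\begin{center}\small
\begin{tabular}{|c|c|c|c|c|}
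\hline
No. & $P_3,\dots,P_7$ & $n_{1,2},n_{2,5},n_{1,3},n_{1,4}$ & other pairs & $K^3(B^{(5)})$\\ \hline
1 & $0,0,0,0,0$ & $3,2,2,1$ & & $1/60$\\
2 & $0,0,0,1,1$ & $4,1,3,1$ & & $1/20$\\
3 & $0,0,0,1,0$ & $5,0,4,0$ & $(1,5)$ & $1/30$\\
4 & $0,0,1,0,1$ & $1,4,1,0$ & & $1/30$\\
5 & $0,0,1,1,2$ & $2,3,2,0$ & & $1/15$\\
6 & $0,1,0,1,2$ & $5,1,0,3$ & & $1/20$\\
7 & $0,1,0,1,1$ & $6,0,1,2$ & $(1,5)$ & $1/30$\\
8 & $0,1,1,1,2$ & $4,2,0,1$ & $(1,5)$ & $1/20$\\
9 & $0,1,1,1,1$ & $4,2,0,1$ & $(1,6)$ & $1/60$\\
10 & $0,1,1,1,1$ & $5,1,1,0$ & $2\times(1,5)$ & $1/30$\\
11 & $1,1,1,1,2$ & $0,2,2,3$ & & $1/60$\\ \hline
\end{tabular}
\end{center}

One recovers $B_V$ from $B^{(5)}$ by packing. Each new pair is $u(b,r)+u'(b',r')$, where $u,u'>0$ are coprime and $b/r$, $b'/r'$ are consecutive terms of $\frac12,\frac25,\frac13,\frac14,\frac15,\dots$. Forming it lowers the volume by
$$\frac{uu'}{rr'(ur+u'r')}.$$
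This loss is increasing and superadditive in $(u,u')$.

\smallskip\noindent{\bf Nos. 3--7.}
The total loss is at most $0$, $\frac1{55}+\frac4{345}$, $\frac3{95}+\frac2{105}$, $\frac1{30}$ and $\frac1{66}+\frac1{130}$ respectively. So $K^3>\frac1{292}$.

\smallskip\noindent{\bf Nos. 1, 9, 11.}
Each new pair costs at least $\frac1{120}$, so there is exactly one. Positivity of the volume leaves $(3,7)$, $(3,8)$, $(4,11)$, $(5,13)$, $(2,7)$ and $(3,11)$. The resulting volumes are $\frac1{420}$, $\frac1{120}$, $\frac1{220}$, $\frac1{156}$, $\frac1{210}$ and $\frac1{660}$. The last occurs only in No.~11, where it contradicts (a).

\smallskip\noindent{\bf No. 8.}
The loss from the slopes $\frac12,\frac25$ is $\frac2{45}$, or $\frac{16}{385}$, or at most $\frac3{80}$. The remaining loss is $0$ or $\frac1{180}$. The only volume in $(0,\frac1{292})$ is $\frac2{693}$, which contradicts (a).

\smallskip\noindent{\bf No. 2.}
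If $(2,5)$ is not packed with $(1,2)$, the loss is at most $\frac1{70}+\frac1{52}$, which is too small. Otherwise
$$K^3=\frac1{4(2u+5)}-\frac{v}{12(3v+4)},\qquad u\leq4,\ v\leq3.$$
The two smallest positive values are $\frac1{390}$ and $\frac1{286}$. The first gives $B'$.

\smallskip\noindent{\bf No. 10.}
Either $K^3=\frac1{40}$, or $K^3=\frac1{30}-\frac{u}{10(2u+5)}$ with $u\leq5$. Only $u=4$ is possible, and it gives $B''$.
\end{proof}

\subsection{The baskets $B'$ and $B''$ are not geometric}

Assume $(\sharp)$ and $B_V\in\{B',B''\}$. Formula (\ref{RR}) gives the following plurigenera.
\begin{center}\small
\begin{tabular}{|c|ccccccccc|c|}
\hline
 & $P_2$&$P_3$&$P_4$&$P_5$&$P_6$&$P_7$&$P_8$&$P_9$&$P_{10}$&\\ \hline
$B'$ &0&0&0&0&1&1&1&2&2& $P_{16}=3$\\
$B''$&0&0&1&1&1&1&2&3&3& $P_{14}=4$\\ \hline
\end{tabular}
\end{center}
Set $(a,b,\gamma)=(6,9,2)$ for $B'$ and $(a,b,\gamma)=(4,8,\frac25)$ for $B''$. In both cases $(a+b)^2<390\gamma$.

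Let $h:Y\to X$ be any $\bQ$-factorial terminal minimal model, and write $K$ also for $K_Y$. A Weil divisor $T$ on $Y$ is locally equivalent to $i_QK$ at each basket point $Q=(b_Q,r_Q)$. Reid's formula for $T$ yields the congruences \cite[(2.3)]{BDY1}
$$K^2T\equiv\sum_Q\frac{b_Q^2i_Q}{r_Q}\pmod{\bZ},\qquad
KT^2\equiv-\sum_Q\frac{\overline{b_Qi_Q}(r_Q-\overline{b_Qi_Q})}{r_Q}\pmod{2\bZ}.$$
In particular $390K^2T\in\bZ$.

Suppose $K^2T=0$. For $B'$ the indices are pairwise coprime, so all $i_Q$ vanish. For $B''$ they vanish except possibly at the two points of index $5$, where they are opposite. If these two are nonzero, then $KT^2\equiv-\frac25$ or $-\frac85$ modulo $2\bZ$. Since $KT^2\leq0$ by the Hodge index theorem, we obtain
\begin{equation}\label{gap}
K^2T=0,\ KT^2>-\gamma\quad\Longrightarrow\quad KT^2=0\text{ and all }i_Q=0.
\end{equation}

Let $\mathcal T$ be the group of torsion Weil divisor classes on $X$ which are Cartier outside a finite set. By \cite[Lemma 4.3]{BDY1}, if $q=0$ and $K^2T=KT^2=0$, then $h_*T\in\mathcal T$.

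\begin{lem}\label{tors}
For $\theta\in\mathcal T$ we have $h^0(X,jK+\theta)=P_j$ for all $j\geq1$.
\end{lem}
\begin{proof}
We lift $\theta$ one step at a time, following Kawakita \cite{Kk15}. Take a small $\bQ$-factorialization of $X$, and then extract the crepant divisors one by one, by morphisms of relative Picard number one. At each step replace the divisor by the round-down of its pull-back. This round-down is relatively nef. By relative vanishing, the Euler characteristic of its sum with $jK$ does not change.

We arrive at a minimal model $Y$ and a divisor $T$ with $\chi(Y,jK+T)=\chi(X,jK+\theta)$ for all $j\in\bZ$. Since $\theta\in\mathcal T$, the divisor $T$ is numerically a combination of divisors contracted to points. So $K^2T=KT^2=0$, and all $i_Q$ vanish by (\ref{gap}). By Riemann--Roch,
$$e(\theta):=\chi(X,jK+\theta)-\chi(X,jK)$$
is then independent of $j$. Serre duality gives $e(-\theta)=-e(\theta)$.

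By the vanishing theorem and $P_2=0$, we have $h^0(2K\pm\theta)=\pm e(\theta)$. So $e(\theta)=0$, which proves the lemma for $j\geq2$. Finally $h^0(K+\theta)=0$, because $h^0(2K+2\theta)=0$.
\end{proof}

\begin{lem}\label{fixed}
Let $\Lambda\subset|jK_X|$ be a linear system of positive dimension, with $j\leq a+b+1$. If its fixed part $Z$ is nonzero, then $t:=390K^2Z$ satisfies $t\geq a$ and $P_{j-t}\geq2$.
\end{lem}
\begin{proof}
Let $M$ be the strict transform on $Y$ of a general member of the moving part. Then $KM^2\geq0$, and $u:=390K^2M=j-t$ is an integer with $1\leq u\leq a+b$. The divisor $T=M-uK$ has $K^2T=0$ and $KT^2\geq-u^2/390>-\gamma$. By (\ref{gap}), $\theta:=h_*T$ lies in $\mathcal T$. So $h_*M\sim uK+\theta$ and $Z\sim tK-\theta$. Lemma \ref{tors} gives $P_u\geq2$ and $P_t\geq1$, and the latter forces $t\geq a$.
\end{proof}

\begin{prop}\label{420}
If $(\sharp)$ holds, then $K^3=\frac1{420}$.
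\end{prop}
\begin{proof}
Otherwise $B_V\in\{B',B''\}$. Write $R_j=H^0(X,jK)$, and take nonzero $s\in R_a$ and $s'\in R_{a+1}$. Since $P_u\leq1$ for $u\leq5$, Lemma \ref{fixed} shows that $|bK|$ and $|(b+1)K|$ have no fixed part.

Hence the fixed part $Z$ of $sR_{b+1}+s'R_b$ is the greatest common divisor of $\operatorname{div}(s)$ and $\operatorname{div}(s')$. If $Z\neq0$, then $K^2Z\geq aK^3$ by Lemma \ref{fixed}, so $Z=\operatorname{div}(s)$ because $K$ is ample. Then $s'/s\in R_1=0$, which is absurd.

Thus $s$ and $s'$ have no common component, and $sR_{10}\cap s'R_9=ss'R_{9-a}$. It follows that
$$P_{a+10}\geq P_{10}+P_9-P_{9-a}.$$
This reads $3\geq4$ for $B'$ and $4\geq5$ for $B''$, a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{main}(1) and Corollary \ref{rest}}

By Proposition \ref{420} we may assume $\chi(\OO_V)=1$ and $K^3=\frac1{420}$. By \cite[Theorem 1.1]{BDY2}, $X$ is then a hypersurface of degree $46$ in $\bP(4,5,6,7,23)$, with $\OO_X(K)=\OO_X(1)$. Let $x_i$ be the coordinate of degree $i$.

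The function field of the ambient space is generated by
$$\frac{x_5^2}{x_4x_6},\qquad\frac{x_5x_6}{x_4x_7},\qquad\frac{x_6^2}{x_4^3}$$
together with any Laurent monomial of degree zero which is linear in $x_{23}$. There is a monomial in $x_4,\dots,x_7$ of every degree $\geq4$. So for $m\geq27$ all four functions occur as ratios of sections of $mK$, and $\Phi_m$ is birational. This proves Theorem \ref{main}(1).

Now suppose that $\Phi_m$ is not birational for some $m\geq27$. We have seen that $p_g=q=0$, and Theorem \ref{main}(1) gives $h^{2,0}>0$. Theorem \ref{vol} gives the upper bound for the volume. By \cite[Theorem 1.1]{BDY1} we have $\Vol(V)\geq\frac1{420}$. According to \cite[Section 1]{BDY2}, exactly two canonical 3-folds with $\chi(\OO)\neq1$ have volume $\frac1{420}$, and their pluricanonical maps are birational from degree $23$ on. So the inequality is strict. Finally $30^3>60\cdot420$, whence $m\leq30$. \qed

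\end{document}
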